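\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Rigidity of stable coronas]{Rigidity of the stable coronas of locally subhomogeneous C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that two separable locally subhomogeneous C$^*$-algebras are stably isomorphic whenever the coronas of their stabilizations are isomorphic. This settles the stable form of a question of Sakai for this class, without simplicity, $\mathcal{Z}$-stability or any classification theorem. The proof draws on property (T) and on non-commutative cell complexes.
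\end{abstract}
\maketitle

\section{Introduction}
The \textit{corona} of a C$^*$-algebra $A$ is the quotient $Q(A):=M(A)/A$ of its multiplier algebra, and the \textit{stable corona} of $A$ is $Q(A\otimes\mathbb{K})$. For example, the stable corona of $\mathbb{C}$ is the Calkin algebra. This paper is about recovering $A\otimes\mathbb{K}$ from the abstract C$^*$-algebra $Q(A\otimes\mathbb{K})$.

A question attributed to Sakai in \cite{Ell} asks whether two non-unital simple separable C$^*$-algebras with isomorphic coronas must be isomorphic (see \cite[Question 4.19]{FGVV}). We consider this question for stable separable C$^*$-algebras, simple or not. The difficulty is that an isomorphism of coronas need not have any reasonable lift. Assuming the Continuum Hypothesis, Phillips and Weaver constructed outer automorphisms of the Calkin algebra in \cite{PW}, and Coskey and Farah constructed non-trivial automorphisms of all stable coronas of separable C$^*$-algebras in \cite{CF}. Under forcing axioms, lifting theorems were proved by Farah in \cite{Fa1} and by Vignati in \cite{Vig}. See \cite{AFT} for recent consequences and \cite{FGVV} for a survey.

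Much less is known in ZFC. The boundary maps show that the stable corona remembers the $K$-groups. Farah used property (T) to distinguish the Calkin algebra from $Q(\mathcal{O}_\infty\otimes\mathbb{K})$ in \cite{Fa2}. Farah and Szab\'o proved in \cite{FS} that the stable corona detects absorption of a strongly self-absorbing C$^*$-algebra, and they answered Sakai's question for the stabilizations of strongly self-absorbing C$^*$-algebras. Theirs is the closest earlier result to ours. Recently it was shown in \cite{Ind} that automorphisms of the Calkin algebra preserve the Fredholm index.

We shall prove in ZFC that, for separable locally subhomogeneous C$^*$-algebras $A$ and $B$,
$$
Q(A\otimes\mathbb{K})\cong Q(B\otimes\mathbb{K})\quad\Longleftrightarrow\quad A\otimes\mathbb{K}\cong B\otimes\mathbb{K}
$$
(Corollary \ref{cor:main}). This class contains all AF, AH and ASH algebras with arbitrary ideal structure. In particular, it contains the Razak--Jacelon algebra \cite{J} and the simple algebras of Villadsen \cite{Vil} and Toms \cite{To}, which lie outside the scope of classification. Up to approximate unitary equivalence, the isomorphism we construct depends functorially on the isomorphism of coronas, and the two induce the same map in $K$-theory (Theorem \ref{thm:main}). We do not settle the question for all stable separable C$^*$-algebras, and we do not treat non-stable coronas.

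Our approach has a loose parallel in Nawata's classification of finite group actions on stably projectionless C$^*$-algebras \cite{Na}. He found the projections that the algebra lacks in Kirchberg's quotient of a relative commutant. He then reduced the conjugacy of two actions to the Murray--von Neumann equivalence of two projections in a multiplier algebra, each of which cuts one of the actions out of a common amplification \cite[Corollary 4.5]{Na}. Our proof has two analogous steps, with a finite subset of $A$ in place of an action. First we realize the sequence algebra of $M(A)$ as a quotient of a relative commutant in $Q(A)$, and we show that isomorphisms of coronas respect this quotient. This gives approximate isomorphisms $\Theta_t$ that vary slowly with $t$, but slow variation does not imply convergence. To obtain convergence, we present a finite subset of $A$ as the compression of scalar matrices by a projection over $M(A)$. The scalar matrices do not move, and the projections can be compared by partial isometries whose errors are summable.

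The use of Kazhdan's property in this setting goes back to Wassermann \cite{Wa}, and Lemma \ref{lem:mult} is a variant of the technique of \cite{Fa2} and \cite{FS}. The use of a cone to turn bounded control into arbitrarily fine control is familiar from controlled $K$-theory \cite{PeW}.

The plan is as follows. Section \ref{sec:pre} fixes notation and recalls known results. In Section \ref{sec:lift}, we lift an isomorphism between the coronas of arbitrary stable separable C$^*$-algebras to their sequence algebras, compatibly with countably many changes of coordinates (Theorem \ref{thm:lift}). In Section \ref{sec:res}, we introduce resolvable finite sets and prove a Cauchy property for them (Proposition \ref{pro:cauchy}). Section \ref{sec:main} contains the main theorem and applications to automorphism groups and to actions with the Rohlin property.

\section{Preliminaries}\label{sec:pre}

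\subsection{Notations}\label{sec:not}
Homomorphisms are $*$-homomorphisms. We write $\dot X$ for the class in $Q(A)$ of $X\in M(A)$, and $Q(\alpha)$ for the map of coronas induced by an isomorphism $\alpha$. If $A$ is stable, then $M(A)$ contains isometries $r_1,r_2,\dots$ with $\sum_n r_nr_n^*=1$ strictly, so that $\|ar_n\|\to0$ for all $a\in A$. In this case the boundary maps $\partial:K_{*+1}(Q(A))\to K_*(A)$ are isomorphisms.

Let $J$ be a separable C$^*$-algebra, let $J_0$ be a C$^*$-subalgebra containing an approximate unit of $J$, and let $T_1,T_2,\ldots\in M(J)$. The theory of quasicentral approximate units \cite{Ar} provides positive elements $g_m\in J_0$ such that $\sum_m g_m^2=1$ strictly and $\sum_m\|[g_m,T_k]\|<\infty$ for each $k$. Then $T_k-\sum_m g_mT_kg_m\in J$. We call $(g_m)_m$ a \textit{quasicentral partition}.

\subsection{Sequence algebras and sparse matrices}
For a countably infinite set $I$ and a C$^*$-algebra $C$, put $C^I:=\ell^\infty(I,C)/c_0(I,C)$ and $C^\infty:=C^{\mathbb{N}}$. We regard $C$ as the subalgebra of constant functions. The inclusion $C\subset C^\infty$ is injective on $K$-theory, since an equivalence of projections or a homotopy of unitaries over $C^\infty$ lifts to almost all coordinates.

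A scalar matrix indexed by $I\times I$ is \textit{sparse} if its entries are bounded and the number of non-zero entries in a row or a column is bounded. A sparse matrix acts linearly on $\ell^\infty(I,C)$ and on $C^I$. Examples are multiplication by $z\in\ell^\infty(I)$ and pullback along a partially defined map with fibres of bounded size. (Functions on subsets of $I$ are always extended by zero.) For a bijection $g$ between two subsets of $I$, let $g_*$ be the pullback along $g^{-1}$. By a greedy edge colouring, every sparse matrix is a finite sum of matrices of the form $zg_*$.

\subsection{Approximate unitary equivalence}
For homomorphisms $\phi,\psi:A\to B$ of separable C$^*$-algebras, we write $\phi\approx\psi$ if $\Ad(u_n)\circ\phi\to\psi$ pointwise for some unitaries $u_n\in M(B)$. If $B$ is stable, the unitaries can be taken in the unitization $\tilde B$. This is well known, and here is a proof by the argument of \cite[Lemma 3.4]{Na}. Write $B=B_0\otimes\mathbb{K}$. Each element of $B_0\otimes M_n$ is a product of two elements of square zero in $B_0\otimes M_{2n}$, so $B\subset\overline{\mathrm{GL}(\tilde B)}$. Given a unitary $u\in M(B)$ and an approximate unit $(h_n)$ of $B$, choose invertible $z_n\in\tilde B$ with $\|z_n-uh_n\|\to0$. Then $z_n|z_n|^{-1}b\to ub$ for all $b\in B$, which suffices.

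Elliott's intertwining argument \cite[Corollary 2.3.4]{Ro} therefore takes the following form.

\begin{thm}\label{thm:elliott}
Let $A$ and $B$ be stable separable C$^*$-algebras. If homomorphisms $\phi:A\to B$ and $\psi:B\to A$ satisfy $\psi\circ\phi\approx\id_A$ and $\phi\circ\psi\approx\id_B$, then there is an isomorphism $\theta:A\to B$ with $\theta\approx\phi$.
\end{thm}

\subsection{Property (T)}
Put $\Gamma:=(\mathbb{Z}^3\oplus\mathbb{Z}^3)\rtimes SL_3(\mathbb{Z})$. The group $\mathbb{Z}^3\rtimes SL_3(\mathbb{Z})$ has property (T) \cite[Section 1.7]{BHV}, and $\Gamma=\Gamma_1\Gamma_2$ for two subgroups isomorphic to it. A sufficiently almost invariant unit vector is moved by less than $1/2$ by all of $\Gamma_1$ and $\Gamma_2$, hence by less than $1$ by all of $\Gamma$. So $\Gamma$ has property (T). We fix a finite set $S\subset\Gamma$ and $\kappa>0$ such that, for every unitary representation $U$ of $\Gamma$ and every vector $\xi$,
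\begin{equation}\label{eq:T}
\|\xi-\xi_0\|\leq\kappa^{-1}\max_{\gamma\in S}\|U(\gamma)\xi-\xi\|,
\end{equation}
where $\xi_0$ is the projection of $\xi$ onto the invariant vectors.

\begin{lem}\label{lem:reps}
For each $n\geq1$, the group $\Gamma$ has $3^n$ pairwise inequivalent irreducible unitary representations of dimension $26\cdot27^{n-1}$.
\end{lem}
\begin{proof}
Let $V$ be the set of row vectors in $(\mathbb{Z}/3^n)^3$ that are not divisible by $3$. It has $26\cdot27^{n-1}$ elements, and $SL_3(\mathbb{Z})$ acts transitively on it. For $c\in\mathbb{Z}/3^n$, let $((a,b),\gamma)\in\Gamma$ act on $\xi\in\ell^2(V)$ by
$$
(((a,b),\gamma)\xi)(v):=\exp\bigl(2\pi\sqrt{-1}\,v(a+cb)/3^n\bigr)\,\xi(v\gamma).
$$
Distinct pairs $(c,v)$ give distinct characters of $\mathbb{Z}^3\oplus\mathbb{Z}^3$. Hence these representations are irreducible and pairwise inequivalent.
\end{proof}

\subsection{Locally subhomogeneous C$^*$-algebras}
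A C$^*$-algebra is \textit{subhomogeneous} if the dimensions of its irreducible representations are bounded. It is \textit{locally subhomogeneous} if every finite subset lies arbitrarily close to a subhomogeneous C$^*$-subalgebra. The latter property passes from $A$ to $A\otimes\mathbb{K}$.

The \textit{non-commutative cell complexes} form the smallest class that contains the finite-dimensional C$^*$-algebras and that contains, with $C_0$, every pullback
\begin{equation}\label{eq:pullback}
C=\{(c,f)\in C_0\oplus C(\mathbb{D}^n,M_k)\ |\ f|_{S^{n-1}}=\varphi(c)\}.
\end{equation}
Here $n\geq1$, $\mathbb{D}^n$ is the closed unit ball of $\mathbb{R}^n$, and $\varphi:C_0\to C(S^{n-1},M_k)$ is a unital homomorphism. We need the following theorem of Elliott, Niu, Santiago and Tikuisis \cite[Section 2]{ENST}.

\begin{thm}\label{thm:ENST}
Let $C'$ be a separable unital subhomogeneous C$^*$-algebra, $F\subset C'$ a finite set and $\epsilon>0$. Then there are a non-commutative cell complex $C$ and a unital homomorphism $C\to C'$ whose image contains $F$ up to $\epsilon$.
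\end{thm}

\section{Lifting to sequence algebras}\label{sec:lift}
In this section we lift isomorphisms of coronas to sequence algebras. Throughout it, $A$ and $B$ are arbitrary stable separable C$^*$-algebras, $I$ is a countably infinite set, and $\mathcal{T}$ is a countable family of sparse matrices over $I$.

Let $(\sigma_i,H_i)_{i\in I}$ be pairwise inequivalent finite-dimensional irreducible representations of $\Gamma$, to be chosen below. Put $H:=\bigoplus_iH_i$ and $\sigma:=\bigoplus_i\sigma_i$, and let $P_i$ be the projection onto $H_i$. Put $A_H:=K(H)\otimes A$. For $d\in B(H)$, we also write $d$ for $d\otimes1\in M(A_H)$, and we write $\rho_A(d)$ for its class in $Q(A_H)$. Define
\begin{align*}
\iota&:\ell^\infty(I,M(A))\to M(A_H),&\iota(f)&:=\sum_iP_i\otimes f(i),\\
E&:M(A_H)\to\ell^\infty(I,M(A)),&E(X)(i)&:=E_i(X):=(\mathrm{tr}\otimes\id)(P_iXP_i),
\end{align*}
where $\mathrm{tr}$ is the normalized trace of $B(H_i)$. Then $\iota$ is a unital homomorphism whose range commutes with $\sigma(\Gamma)$. The map $E$ is unital, completely positive and invariant under $\Ad(\sigma(\Gamma))$, and $E\circ\iota=\id$. Since $E(A_H)\subset c_0(I,A)$, it induces a surjective map
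$$
\dot E:Q(A_H)\to M(A)^I.
$$

\begin{lem}\label{lem:D}
One can choose $(\sigma_i)_{i\in I}$ and a separable unital C$^*$-algebra $D\subset B(H)$ containing $K(H)$ and $\sigma(\Gamma)$ with the following property. For each $T\in\mathcal{T}$ there are finitely many $b_l,c_l\in D$ such that, for every $A$, the map $\lambda(X):=\sum_lb_lXc_l$ on $M(A_H)$ satisfies
$$
\lambda\circ\iota=\iota\circ T\quad\text{and}\quad E\circ\lambda=T\circ E.
$$
\end{lem}
\begin{proof}
The matrices with this property form an algebra. For $z\in\ell^\infty(I)$ we can take $\lambda(X)=(\sum_iz(i)P_i)X$. So it suffices to treat matrices $(g_k)_*$ for partial bijections $g_1,g_2,\dots$ of $I$, and we may assume that $g_1$ is a transitive permutation.

Give the letters $g_k^{\pm1}$ the weight $k$. There are at most $3^n$ words of total weight $n$. Fix a base point of $I$, and let $\ell(i)$ be the least weight of a word that carries it to $i$. By Lemma \ref{lem:reps}, we can choose the $\sigma_i$ so that $\dim H_i=26\cdot27^{\ell(i)}$.

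Since $|\ell(g_ki)-\ell(i)|\leq k$, each $g_k$ splits into finitely many partial bijections $g$ on each of which $\dim H_{gi}/\dim H_i$ is constant. This constant is an integer $m$ or its inverse. In the first case, choose $t_1,\dots,t_m\in B(H)$ that vanish on $H_i$ for $i\notin\mathrm{dom}(g)$, and that map $H_i$ isometrically onto $m$ orthogonal summands of $H_{gi}$ for $i\in\mathrm{dom}(g)$. Then $\lambda(X)=\sum_lt_lXt_l^*$ works for $g_*$, and $\lambda(X)=m^{-1}\sum_lt_l^*Xt_l$ works for $(g^{-1})_*$. The second case is the first case for $g^{-1}$. We have used only countably many operators, and we let $D$ be generated by them, $K(H)$ and $\sigma(\Gamma)$.
\end{proof}

Fix such a choice. An isomorphism $\Phi:Q(A_H)\to Q(B_H)$ is called \textit{normalized} if $\Phi(\rho_A(d))=\rho_B(d)$ for all $d\in D$. The proof of the next lemma combines an absorption argument of the type due to Voiculescu and Kasparov \cite{Ka} with Pe\l czy\'nski's decomposition method.

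\begin{lem}\label{lem:normal}
For every isomorphism $\Phi:Q(A_H)\to Q(B_H)$ there is a unitary $u\in Q(B_H)$ such that $\Ad(u)\circ\Phi$ is normalized.
\end{lem}
\begin{proof}
Put $\psi:=\Phi\circ\rho_A|_D$ and $\rho:=\rho_B|_D$. We first construct an isometry $v\in Q(B_H)$ with $\psi(d)v=v\rho(d)$ for all $d\in D$.

Let $(e_{pq})$ be matrix units of $K(H)$. Since $A$ is stable and $\Phi$ is unital, there are isometries $s_1,s_2,\ldots\in Q(B_H)$ with mutually orthogonal ranges under $\psi(e_{11})$. The formula $\omega_m(e_{pq}):=\psi(e_{p1})s_m\rho(e_{1q})$ extends to linear isometries $\omega_m:K(H)\to Q(B_H)$ that satisfy
$$
\omega_m(f)^*\omega_l(f')=\delta_{ml}\,\rho(f^*f'),\qquad\psi(d)\omega_m(f)\rho(d')=\omega_m(dfd')
$$
for $f,f'\in K(H)$ and $d,d'\in D$.

Take a dense sequence $(d_k)$ in $D$, lifts $T_k$ of $\psi(d_k)$, and a strictly positive element $h\in B_H$. Let $(g_m)$ be a quasicentral partition in $B_H$ for the $d_k$. Choose positive contractions $f_m\in K(H)$ such that $\|f_m^2g_m-g_m\|<2^{-m}$ and $\|[f_m,d_k]\|<2^{-m}$ for $k\leq m$. Lift $\omega_m(f_m)$ to a contraction $W_m'$, and put $W_m:=W_m'(1\otimes r_{n_m})$, where the isometries $r_n\in M(B)$ are as in Section \ref{sec:not}. Each $1\otimes r_n$ commutes with $D$, and $\|b(1\otimes r_n)\|\to0$ for $b\in B_H$. Hence we can choose the $n_m$ inductively so that
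\begin{gather*}
\|W_m^*W_m-f_m^2\|<2^{-m},\qquad\|W_l^*W_m\|<4^{-m}\quad(l<m),\\
\|hW_m\|<2^{-m},\qquad\|T_kW_m-W_md_k\|<2^{-m}\quad(k\leq m).
\end{gather*}
The elements $g_lW_l^*W_mg_m-\delta_{lm}g_m^2$ belong to $B_H$, and their norms are summable over $l$ and $m$. It follows that the partial sums of $W:=\sum_mW_mg_m$ are bounded, and that $\sum_mW_mg_mb$ converges for all $b\in B_H$. The series $\sum_mhW_mg_m$ converges as well. So $W$ is a strict limit in $M(B_H)$, and $W^*W-1\in B_H$. Moreover
$$
T_kW-Wd_k=\sum_m\bigl((T_kW_m-W_md_k)g_m+W_m[d_k,g_m]\bigr)
$$
is a norm convergent series in $B_H$. Thus $v:=\dot W$ is as required.

The same argument for $\Phi^{-1}$ gives an isometry that intertwines in the opposite direction. Consider the commutant of $(\psi\oplus\rho)(D)$ in $M_2(Q(B_H))$, and its projections $p=1\oplus0$ and $q=0\oplus1$. In its Murray--von Neumann semigroup we have shown that $[q]\leq[p]\leq[q]$. Since $M(A)$ and $M(B)$ contain unital copies of $\mathcal{O}_2$, we also have $[p]=2[p]$ and $[q]=2[q]$. Writing $[p]=[q]+x$, we get $[p]=2[q]+x=[q]+[p]$. By symmetry $[q]=[p]+[q]$. Hence $p$ is equivalent to $q$, and this gives $u$.
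\end{proof}

Let $\Omega_i\in H_i\otimes\overline{H_i}$ be the unit vector corresponding to the normalized identity operator. By Schur's lemma, the $\Omega_i$ form an orthonormal basis of the invariant vectors of $\sigma\otimes\bar\sigma$.

\begin{lem}\label{lem:mult}
The restriction of $\dot E$ to $Q(A_H)\cap\rho_A(\sigma(\Gamma))'$ is a homomorphism.
\end{lem}
\begin{proof}
Let $X\in M(A_H)$ commute with $\sigma(\Gamma)$ modulo $A_H$. Represent $A$ faithfully and nondegenerately on a Hilbert space $L$. For a unit vector $\eta\in L$, put $\xi:=X(\Omega_i\otimes\eta)\in H\otimes\overline{H_i}\otimes L$, where $X$ acts on the first and third factors. For the representation $\sigma\otimes\bar\sigma_i\otimes1$ we have $\xi_0=\Omega_i\otimes E_i(X)\eta$. So \eqref{eq:T} gives
$$
\langle(E_i(X^*X)-E_i(X)^*E_i(X))\eta,\eta\rangle=\|\xi-\xi_0\|^2\leq\kappa^{-2}\max_{\gamma\in S}\|[\sigma(\gamma),X]P_i\|^2.
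$$
The right side does not depend on $\eta$, and it tends to $0$ as $i\to\infty$. The same holds for $X^*$. Hence $\dot X$ lies in the multiplicative domain of $\dot E$.
\end{proof}

Thus $M(A)^I$ is a quotient of a relative commutant in the corona. The next lemma will show that the kernel is intrinsic. Its proof is a version of Day's convexity argument.

\begin{lem}\label{lem:states}
Let $\tau$ be a state on $Q(A_H)$ that is invariant under $\Ad(\rho_A(\sigma(\Gamma)))$. If $X\in M(A_H)$ and $E(X)=0$, then $\tau(\dot X)=0$.
\end{lem}
\begin{proof}
We may assume that $X$ is a self-adjoint contraction. Fix $\epsilon>0$, and put $R:=1/(\kappa^2\epsilon)$ and $u_\gamma:=\sigma(\gamma)$. For $Z=(Z_\gamma)_{\gamma\in S}$, put $\delta Z:=\sum_{\gamma\in S}(u_\gamma Z_\gamma u_\gamma^*-Z_\gamma)$.

Suppose first that $X\in A_H$. Let $\omega$ be a positive functional on $A_H$ of norm at most one. The standard form \cite{Ha} of $A_H^{**}=B(H)\bar\otimes A^{**}$ is $H\otimes\overline H\otimes L$, where $L$ is the standard form of $A^{**}$. The canonical implementation of $\Ad(u_\gamma)$ is $U(\gamma)=\sigma(\gamma)\otimes\bar\sigma(\gamma)\otimes1$. Let $\xi$ be the vector in the positive cone that represents $\omega$. The Powers--St\o rmer inequality gives $\|U(\gamma)\xi-\xi\|^2\leq\|\omega\circ\Ad(u_\gamma)-\omega\|$. We have $\xi_0=\sum_i\Omega_i\otimes\eta_i$ for some $\eta_i\in L$, and so $\langle X\xi_0,\xi_0\rangle=\sum_i\langle E_i(X)\eta_i,\eta_i\rangle=0$. By \eqref{eq:T},
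$$
\omega(X)\leq2\|\xi-\xi_0\|\leq\epsilon+R\sum_{\gamma\in S}\|\omega\circ\Ad(u_\gamma)-\omega\|.
$$
In other words, $\inf_Z\omega(X-\delta Z)\leq\epsilon$, where the $Z_\gamma$ range over the self-adjoint elements of $A_H$ of norm at most $R$. The functionals $\omega$ form a weak$^*$ compact convex set, and $\omega(X-\delta Z)$ is affine in each variable and continuous in $\omega$. By the minimax theorem \cite{Fan}, there is one such $Z$ with $X\leq2\epsilon+\delta Z$.

Now let $X$ be general. Take a quasicentral partition $(g_m)$ for $X$ inside $J_0:=\iota(c_0(I,A))$. Choose positive contractions $c_m\in J_0$ with $\|c_mg_m-g_m\|<2^{-m}$, and put $X_m:=c_mXc_m\in A_H$. Then $E(X_m)=0$ and $X-\sum_mg_mX_mg_m\in A_H$. Choose $Z^{(m)}$ for $X_m$ as above, and put $Z_\gamma:=\sum_mg_mZ^{(m)}_\gamma g_m\in M(A_H)$. The $g_m$ commute with the $u_\gamma$, so
$$
\sum_mg_mX_mg_m\leq2\epsilon+\delta Z.
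$$
Therefore $\tau(\dot X)\leq2\epsilon$. We conclude by letting $\epsilon\to0$ and replacing $X$ with $-X$.
\end{proof}

A normalized isomorphism $\Phi$ fixes $\rho_A(e_{11})$. So it determines an isomorphism $\Phi_0:Q(A)\to Q(B)$ by $\Phi(e_{11}\otimes x)=e_{11}\otimes\Phi_0(x)$.

\begin{thm}\label{thm:lift}
For every normalized isomorphism $\Phi:Q(A_H)\to Q(B_H)$ there is a unique isomorphism $\Theta_\Phi:M(A)^I\to M(B)^I$ with $\Theta_\Phi\circ\dot E=\dot E\circ\Phi$. It has the following properties. \\
(i) $\Theta_\Phi$ commutes with every $T\in\mathcal{T}$. \\
(ii) $\Theta_{\Psi\circ\Phi}=\Theta_\Psi\circ\Theta_\Phi$ whenever $\Psi$ is normalized and composable with $\Phi$. \\
(iii) $\Theta_\Phi(A^I)=B^I$. For $x\in M(A)$, the image of $\Theta_\Phi(x)$ in $Q(B)^I$ is the constant $\Phi_0(\dot x)$.
\end{thm}
\begin{proof}
Write $\dot\iota(f)$ for the class of $\iota(f)$ in the corona. By Lemma \ref{lem:mult}, $\dot E\circ\Phi\circ\dot\iota$ is a unital homomorphism from $\ell^\infty(I,M(A))$ to $M(B)^I$. Since $\Phi$ fixes each $P_i$, it vanishes on finitely supported functions. Let $\Theta_\Phi$ be the induced homomorphism on $M(A)^I$.

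For each state $\omega$ on $M(B)^I$, the state $\omega\circ\dot E\circ\Phi$ is invariant. Applying Lemma \ref{lem:states} to $X-\iota(E(X))$, we obtain $\Theta_\Phi\circ\dot E=\dot E\circ\Phi$. As $\dot E$ is surjective, this gives uniqueness and (ii). In particular, $\Theta_{\Phi^{-1}}$ is the inverse of $\Theta_\Phi$. Property (i) holds because $\Phi$ commutes with the maps induced by the $\lambda$ of Lemma \ref{lem:D}.

To prove (iii), let $X$ be a lift of $\Phi(\dot\iota(f))$. We have $\rho_A(P_i)\dot\iota(f)=P_i\otimes\dot f(i)$, and $\Phi$ fixes the matrix units of $B(H_i)$. So the class of $P_iXP_i$ is $P_i\otimes\Phi_0(\dot f(i))$, and $E_i(X)$ is a lift of $\Phi_0(\dot f(i))$ for every $i$. This proves the second assertion and the inclusion $\Theta_\Phi(A^I)\subset B^I$. The reverse inclusion follows by symmetry.
\end{proof}

\section{Resolvable sets}\label{sec:res}
In this section we present finite sets as compressions of scalar matrices, and we use such presentations to control homomorphisms between sequence algebras.

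\begin{Def}\label{def:res}
Let $C$ be a unital C$^*$-algebra. A \textit{tower} in $C$ consists of disjoint finite sets $Y_0,Y_1,\dots$ and positive elements $b_y\in C$ such that, for some $L\geq1$,
\begin{itemize}
\item $\sum_{y\in Y_s}b_y=1$ for every $s$;
\item if $y\in Y_s$ and $|s-s'|\leq1$, then $b_yb_{y'}\neq0$ for at most $L$ elements $y'\in Y_{s'}$.
\end{itemize}
A finite set $F$ of self-adjoint elements of $C$ is \textit{resolvable} if there are an integer $N$, columns $x_y\in M_{N,1}(C)$ and self-adjoint scalar matrices $\pi_y(a)\in M_N$ for $a\in F$, such that the elements $b_y:=x_y^*x_y$ form a tower and, for some $L$,
\begin{equation}\label{eq:res}
\Bigl\|\sum_{y\in Y_s}(x_ya-\pi_y(a)x_y)^*(x_ya-\pi_y(a)x_y)\Bigr\|^{1/2}\leq L2^{-s},\qquad a\in F,\ s\geq0.
\end{equation}
\end{Def}

We call $s$ the \textit{level} of $y\in Y_s$, and we say that $y$ and $y'$ \textit{overlap} if $b_yb_{y'}\neq0$. This is equivalent to $x_yx_{y'}^*\neq0$. Inserting $\sum_yb_y=1$ at the intermediate levels shows that, for $r\geq1$ and $|s-s'|\leq r$, an element of $Y_s$ overlaps at most $L^r$ elements of $Y_{s'}$. Columns of different but bounded lengths may be padded with zeros. A unital homomorphism maps resolvable sets to resolvable sets.

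\begin{lem}\label{lem:cell}
In a non-commutative cell complex, every finite set of self-adjoint elements can be approximated arbitrarily well by resolvable sets.
\end{lem}
\begin{proof}
Let $\zeta\in M_{k^2,1}(M_k)$ be the column $(k^{-1/2}e_{pq})_{p,q}$. Then
\begin{equation}\label{eq:zeta}
\zeta^*\zeta=1,\qquad\zeta b=(1_k\otimes b)\zeta\quad(b\in M_k),
\end{equation}
where $1_k\otimes b$ is regarded as a scalar matrix of size $k^2$. Using one such column for each summand, we see that every finite set in a finite-dimensional C$^*$-algebra is resolvable.

Let $C$ be a pullback as in \eqref{eq:pullback}, and assume the lemma for $C_0$. Regard $\varphi(c)$ as a function of $z\neq0$ that depends only on $z/|z|$. Let $F$ be a finite set of self-adjoint elements $a=(c_a,f_a)$. We approximate the $c_a$ by a resolvable set, add the small correction $|z|\varphi(c_a'-c_a)(z)$ to $f_a$, and reparametrize the radius. After this perturbation, we may assume that the $c_a$ are resolved by data $(Y_s,x_y,\pi_y,L)$, and that $f_a=\varphi(c_a)$ on a collar $\{r\leq|z|\leq1\}$ with $0<r<1$. We shall show that $F$ is then resolvable. Put $b_y(z):=\varphi(x_y^*x_y)(z)$ and $\Lambda(t):=\max\{0,1-|t|\}$. We need three families of scalar functions.

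\textit{The first family.} Let $\Xi:\mathbb{D}^n\to\mathbb{R}^d$ list the real coordinates of the matrices $f_a(z)$ for $a\in F$. For $m\geq1$, let $(g_j)_{j\in J_m}$ be the non-zero functions among $\prod_{l=1}^d\Lambda(2^m\Xi_l-j_l)$, where $j\in\mathbb{Z}^d$. Let level $0$ consist of the constant function $1$. This is a tower in $C(\mathbb{D}^n)$. For $j\in J_m$, the oscillation of each $f_a$ on $\{g_j\neq0\}$ is at most a constant times $2^{-m}$. Pick a point $z_j$ in this set.

\textit{The second family.} For $m\geq1$ and $\mathbf{y}=(y_1,\dots,y_k)\in\mathbf{Y}_m:=(Y_m)^k$, define on the collar
$$
\nu_{\mathbf{y}}(z):=\det\Bigl(\sum_{l=1}^kb_{y_l}(z)\Bigr)\prod_{l=1}^k\|b_{y_l}(z)\|,\qquad\mu_{\mathbf{y}}:=\nu_{\mathbf{y}}\Big/\sum_{\mathbf{y}'\in\mathbf{Y}_m}\nu_{\mathbf{y}'}.
$$
The denominator is positive. Indeed, the matrices $b_y(z)\in M_k$ with $y\in Y_m$ sum to $1$, so at most $k$ non-zero ones among them already have an invertible sum. For $y'$ of any level, invertibility gives
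\begin{equation}\label{eq:star}
\mu_{\mathbf{y}}(z)\neq0\ \text{and}\ b_{y'}(z)\neq0\quad\Longrightarrow\quad y'\text{ overlaps some }y_l.
\end{equation}
Also, $\mu_{\mathbf{y}'}(z)\neq0$ implies that $b_{y'_l}(z)\neq0$ for all $l$. So the $\mu_{\mathbf{y}}$ form a tower on the collar. Here we let $\mathbf{Y}_0$ be a single point, whose function is the constant $1$ on all of $\mathbb{D}^n$.

\textit{The third family.} Put $\lambda(z):=\min\{1,(1-|z|)/(1-r)\}$ and
$$
h_{s,i}:=\Lambda((2s+1)\lambda-i),\qquad0\leq i\leq2s+1.
$$
These functions sum to $1$ for each $s$. On the sphere, $h_{s,0}=1$ and the others vanish. For $i\leq2s$, the function $h_{s,i}$ vanishes on $\{|z|\leq r\}$. If $|s-s'|\leq1$ and $h_{s,i}h_{s',i'}\neq0$, then $|i-i'|\leq3$.

Let $W_s$ be the set of triples $w=(i,j,\mathbf{y})$ with
$$
0\leq i\leq2s+1,\qquad j\in J_{\min\{i,s\}},\qquad\mathbf{y}\in\mathbf{Y}_{\min\{i,2s+1-i\}},
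$$
and put $\chi_w:=h_{s,i}g_j\mu_{\mathbf{y}}$. These are continuous functions on $\mathbb{D}^n$, and $\sum_{w\in W_s}\chi_w=1$. If $w\in W_s$ and $w'\in W_{s'}$ overlap and $|s-s'|\leq1$, then the levels of $j$ and $j'$ differ by at most $3$, and those of $\mathbf{y}$ and $\mathbf{y}'$ by at most $5$. Hence $(\chi_w)$ is a tower in $C(\mathbb{D}^n)$.

We now define a resolution of $F$. Its labels at level $s$ are of two kinds. Those of the first kind are the pairs $(w,y)$, where $w=(i,j,\mathbf{y})\in W_s$, $i\leq s$ and $y\in Y_s$. We put
$$
x_{(w,y)}:=(\delta_{i0}\,x_y,\ \chi_w^{1/2}\varphi(x_y)),\qquad\pi_{(w,y)}(a):=\pi_y(c_a).
$$
Those of the second kind are the $w=(i,j,\mathbf{y})\in W_s$ with $i>s$. We put
$$
x_w:=(0,\ \chi_w^{1/2}\zeta),\qquad\pi_w(a):=1_k\otimes f_a(z_j).
$$
There is exactly one $w\in W_s$ with $i=0$. So these are columns over $C$, and the elements $x^*x$ of level $s$ sum to $1$. The estimate \eqref{eq:res} holds with a new constant. For the first kind this follows from \eqref{eq:res} in $C_0$, because $\chi_w$ is supported in the collar. For the second kind it follows from \eqref{eq:zeta}, because $j\in J_s$.

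It remains to bound the overlaps. Let $|s-s'|\leq1$, and fix a label of level $s'$ with underlying triple $w'$. A label of level $s$ with underlying triple $w$ can overlap it only if $\chi_w\chi_{w'}\neq0$, which leaves boundedly many $w$. Fix such a $w$ with $i\leq s$. We must bound the number of $y\in Y_s$ for which $(w,y)$ overlaps the fixed label. If the fixed label is $(w',y')$, then $y$ overlaps $y'$, so there are at most $L$ choices. Otherwise it is $w'=(i',j',\mathbf{y}')$ with $s'<i'\leq i+3\leq s'+4$. The level $m'=2s'+1-i'$ of $\mathbf{y}'$ then lies between $s'-3$ and $s'$. If $m'\geq1$, then \eqref{eq:star} leaves at most $kL^4$ choices of $y$. If $m'=0$, then $y$ belongs to the finite set $Y_0\cup\dots\cup Y_4$.
\end{proof}

\begin{cor}\label{cor:dense}
Let $A$ be a separable locally subhomogeneous C$^*$-algebra. Then every finite set of self-adjoint elements of $A$ can be approximated arbitrarily well by resolvable subsets of $M(A)$.
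\end{cor}
\begin{proof}
If $A_0\subset A$ is subhomogeneous, then so is $A_0+\mathbb{C}1\subset M(A)$. Apply Theorem \ref{thm:ENST} and Lemma \ref{lem:cell}.
\end{proof}

The next lemma is standard. What matters for us is that its last estimate is linear in $\eta$ and has no term involving $\delta$.

\begin{lem}\label{lem:pert}
There are universal constants $\delta_0,c_0>0$ with the following property. Let $e_{ij}$ $(i,j\in\{1,2\})$ be matrices of compatible sizes over a unital C$^*$-algebra such that $e_{ij}^*=e_{ji}$ and $\|e_{ij}e_{jl}-e_{il}\|\leq\delta\leq\delta_0$. Then the spectral projection $p_i$ of $e_{ii}$ for $[1/2,\infty)$ satisfies $\|p_i-e_{ii}\|\leq2\delta$. Moreover, there is a partial isometry $w$ with $ww^*=p_1$ and $w^*w=p_2$ such that
$$
\|a_1w-wa_2\|\leq c_0\eta
$$
for all square matrices $a_1,a_2$ satisfying $\|a_ie_{ij}-e_{ij}a_j\|\leq\eta$ for $i,j\in\{1,2\}$.
\end{lem}
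\begin{proof}
The spectrum of $e_{ii}$ lies within $2\delta$ of $\{0,1\}$. Put $z:=p_1e_{12}p_2$. Then $z^*z=p_2+O(\delta)$ and $zz^*=p_1+O(\delta)$. So $w:=z(z^*z+1-p_2)^{-1/2}$ has the required initial and final projections when $\delta_0$ is small. The Cauchy integral formula gives $\|[a_i,p_i]\|=O(\eta)$. Hence $a_1z-za_2$ and $a_2z^*-z^*a_1$ are $O(\eta)$. The binomial series for the inverse square root now gives the estimate for $w$.
\end{proof}

\begin{pro}\label{pro:cauchy}
Let $F$ be a resolvable subset of a unital C$^*$-algebra $C$. Then there are a countable set $I_F\supset\mathbb{N}$ and a countable family $\mathcal{T}_F$ of sparse matrices over $I_F$, containing the coordinate projection onto $\mathbb{N}$, with the following property. Let $C'$ be a unital C$^*$-algebra, and let $\Theta:C^{I_F}\to(C')^{I_F}$ be a unital homomorphism that commutes with $\mathcal{T}_F$. For $a\in C$, let $(\Theta_t(a))_{t\in\mathbb{N}}$ be the restriction to $\mathbb{N}$ of a representative of $\Theta(a)$. Then
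\begin{equation}\label{eq:cauchy}
\lim_{t,t'\to\infty}\ \inf_{u\in U(C')}\ \max_{a\in F}\|u\Theta_{t'}(a)u^*-\Theta_t(a)\|=0.
\end{equation}
\end{pro}
\begin{proof}
Fix data as in Definition \ref{def:res}, with one constant $L$ for both conditions.

\textit{Step 1. The index set.} Consider the grid of nodes $i=(t,s)$, where $t\in\mathbb{N}$ and $s\geq0$. Two nodes are \textit{neighbours} if each of their coordinates differs by at most $1$; in particular, a node is its own neighbour. A \textit{site} over $(t,s)$ is a pair $\alpha=(t,y)$ with $y\in Y_s$. We write $x_\alpha:=x_y$, $\pi_\alpha:=\pi_y$ and $s(\alpha):=s$.

Let $I_2$ be the set of pairs $(\alpha,\beta)$ of sites over neighbouring nodes with $x_\alpha x_\beta^*\neq0$. Each site is the first entry of at most $9L$ such pairs. Let $I_3$ be the set of triples $(\alpha,\beta,\gamma)$ over pairwise neighbouring nodes with $(\alpha,\beta),(\beta,\gamma)\in I_2$. Put $I_F:=\mathbb{N}\sqcup I_2\sqcup I_3$.

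For $(\alpha,\beta)\in I_2$, define a linear map
$$
\Delta_{\alpha\beta}:M_N\to\bigoplus_{a\in F}M_N,\qquad\Delta_{\alpha\beta}(b):=\bigl(2^{s(\alpha)}(\pi_\alpha(a)b-b\pi_\beta(a))\bigr)_{a\in F}.
$$
We give both spaces their Hilbert--Schmidt inner products, and put $R:=(1+\Delta^*\Delta)^{-1}$ at each point of $I_2$. The maps $R$, $R\Delta^*$, $\Delta R$ and $\Delta R\Delta^*$ are contractions. Let $\mathcal{T}_F$ consist of the following sparse matrices:
\begin{itemize}
\item the coordinate projections onto $\mathbb{N}$, $I_2$ and $I_3$;
\item the pullbacks along the flip of $I_2$, and along the projections $q_{12},q_{23},q_{13}$ from $I_3$ to $I_2$ (the last one is only partially defined);
\item the pullbacks along $t\mapsto((t,y),(t,y'))$, for overlapping $y,y'$ of the same level;
\item the map $\Sigma$ on functions on $I_3$ given by $(\Sigma f)(\alpha,\beta,\gamma):=\sum_{\beta'}f(\alpha,\beta',\gamma)$, where $\beta'$ runs over the sites over the same node as $\beta$;
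\item the multiplications by the matrix coefficients of $R$ and $R\Delta^*$.
\end{itemize}

\textit{Step 2. Transport by $\Theta$.} Define $e:I_2\to M_N(C)$ by $e(\alpha,\beta):=x_\alpha x_\beta^*$. We apply $\Theta$, $\Delta$ and $R$ to such functions in the obvious entrywise or tensorial way. We have
$$
\pi_\alpha(a)x_\alpha x_\beta^*-x_\alpha x_\beta^*\pi_\beta(a)=(\pi_\alpha(a)x_\alpha-x_\alpha a)x_\beta^*+x_\alpha(x_\beta a-\pi_\beta(a)x_\beta)^*,
$$
so $\Delta e$ is a bounded function by \eqref{eq:res}. Also $e=Re+R\Delta^*(\Delta e)$. Let $f_1$ and $f_2$ be bounded representatives of $\Theta(e)$ and $\Theta(\Delta e)$, and put
$$
e':=Rf_1+R\Delta^*f_2.
$$
Then $e'$ represents $\Theta(e)$, because $\Theta$ commutes with $R$ and $R\Delta^*$. Moreover $\Delta e'$ is bounded. Both facts remain true after averaging $e'(\alpha,\beta)$ with $e'(\beta,\alpha)^*$, since $\Theta$ commutes with the flip. So we may assume that $e'(\alpha,\beta)=e'(\beta,\alpha)^*$.

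For neighbouring nodes $i$ and $j$, let $e'_{ij}$ be the block matrix whose entries are the $e'(\alpha,\beta)$ with $\alpha$ over $i$ and $\beta$ over $j$, and whose entries off $I_2$ are zero. It has at most $L$ non-zero blocks in each row and column. Let $\pi_i(a)$ be the block diagonal matrix with entries $\pi_\alpha(a)$; it depends only on the level of $i$. Since $\Delta e'$ is bounded, there is a constant $L'$ such that
\begin{equation}\label{eq:exact}
\|\pi_i(a)e'_{ij}-e'_{ij}\pi_j(a)\|\leq L'2^{-s}
\end{equation}
for all $a\in F$ and all neighbours $i,j$ of level at least $s$.

The identity $\sum_{y\in Y_s}x_y^*x_y=1$ gives $\Sigma(q_{12}^*e\cdot q_{23}^*e)=q_{13}^*e$. Hence $e'$ satisfies the same identity modulo $c_0(I_3)$. It follows that, for pairwise neighbours $i,j,l$ with $i=(t,s)$,
\begin{equation}\label{eq:units}
\|e'_{ij}e'_{jl}-e'_{il}\|\to0\quad\text{as }t\to\infty,\text{ uniformly in }s,\ j\text{ and }l.
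\end{equation}
Indeed, this matrix has at most $L^2+L$ non-zero blocks in each row and column. If $\alpha$ and $\gamma$ are joined by a triple in $I_3$ through a site over $j$, then the $(\alpha,\gamma)$ block is a value of the above $c_0$ function. If they are not, then $x_\alpha x_\gamma^*=0$, and the blocks of $e'_{ij}e'_{jl}$ and $e'_{il}$ are both zero.

By \eqref{eq:exact}, \eqref{eq:units} and Lemma \ref{lem:pert}, there is $t_0$ with the following property. For the nodes $i=(t,s)$ with $t\geq t_0$ there are projections $p_i$ with $\|p_i-e'_{ii}\|\to0$ as $t\to\infty$. For neighbours $i,j$ among these nodes there are partial isometries $w_{ij}$ with $w_{ij}w_{ij}^*=p_i$ and $w_{ij}^*w_{ij}=p_j$ such that
$$
\|\pi_i(a)w_{ij}-w_{ij}\pi_j(a)\|\leq c_0L'2^{-s},\qquad a\in F,
$$
whenever $i$ and $j$ have level at least $s$.

\textit{Step 3. A detour through a high level.} Fix $s$, and let $t,t'\geq t_0$. Choose $s_1>s$ with $|t-t'|2^{-s_1}\leq2^{-s}$. Let $w$ be the product of the $w_{ij}$ along the path that goes up from $(t,s)$ to $(t,s_1)$, across to $(t',s_1)$, and down to $(t',s)$. Then $ww^*=p_{(t,s)}$ and $w^*w=p_{(t',s)}$. Write $\pi(a)$ for the common matrix $\pi_{(t,s)}(a)=\pi_{(t',s)}(a)$. Adding up the errors along the path, we get
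\begin{equation}\label{eq:path}
\|\pi(a)w-w\pi(a)\|\leq c_0L'\Bigl(2\sum_{m\geq s}2^{-m}+|t-t'|2^{-s_1}\Bigr)\leq5c_0L'2^{-s}.
\end{equation}

Let $z_t$ be the finite column $(\Theta_t(x_y))_{y\in Y_s}$. Since $\Theta$ is a unital homomorphism,
$$
z_t^*z_t\to1,\qquad\limsup_{t\to\infty}\|z_t\Theta_t(a)-\pi(a)z_t\|\leq L2^{-s}.
$$
The pullback of $e$ along $t\mapsto((t,y),(t,y'))$ is the constant function $x_yx_{y'}^*$ on $\mathbb{N}$. As $\Theta$ commutes with this pullback and $Y_s$ is finite, $\|z_tz_t^*-p_{(t,s)}\|\to0$. Therefore $z_t^*wz_{t'}$ is within $o(1)$ of a unitary $u\in C'$ as $t,t'\to\infty$. By \eqref{eq:path},
$$
\|\Theta_t(a)u-u\Theta_{t'}(a)\|\leq(2L+5c_0L')2^{-s}+o(1),\qquad a\in F.
$$
Since $s$ is arbitrary, \eqref{eq:cauchy} follows.
\end{proof}

\section{Rigidity of stable coronas}\label{sec:main}
We now combine the two preceding sections.

\begin{thm}\label{thm:main}
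Let $A$ and $B$ be stable separable locally subhomogeneous C$^*$-algebras. To each isomorphism $\Phi:Q(A_1)\to Q(A_2)$, where $A_1,A_2\in\{A,B\}$, one can assign an isomorphism $\theta_\Phi:A_1\to A_2$ so that the following hold. \\
(i) $\theta_{\Psi\circ\Phi}\approx\theta_\Psi\circ\theta_\Phi$ whenever the composition is defined. \\
(ii) If $\Phi=\Ad(u)\circ Q(\alpha)$ for an isomorphism $\alpha:A_1\to A_2$ and a unitary $u\in Q(A_2)$, then $\theta_\Phi\approx\alpha$. \\
(iii) $K_*(\theta_\Phi)\circ\partial=\partial\circ K_{*+1}(\Phi)$.
\end{thm}
\begin{proof}
By Corollary \ref{cor:dense}, there is a countable family of resolvable subsets $F$ of $M(A)$ and of $M(B)$ that approximates all finite sets of self-adjoint elements of $A$ and of $B$. Let $I$ be the union of the sets $I_F$ of Proposition \ref{pro:cauchy}, taken to be disjoint apart from their common subset $\mathbb{N}$. Let $\mathcal{T}$ consist of all the families $\mathcal{T}_F$ and the coordinate projections onto the $I_F$. Choose $H$ and $D$ by Lemma \ref{lem:D}.

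For $C\in\{A,B\}$, fix an isometry $V_C\in M(C_H)$ with $V_CV_C^*=e_{11}\otimes1$, and identify $C$ with $C_H$ by $a\mapsto V_C^*(e_{11}\otimes a)V_C$. Then $\Phi$ becomes an isomorphism $Q((A_1)_H)\to Q((A_2)_H)$. Let $\hat\Phi$ be a normalized inner perturbation of it, given by Lemma \ref{lem:normal}. Two choices of $\hat\Phi$ differ by $\Ad(v)$ for a unitary $v$ commuting with $\rho_{A_2}(D)$. By Lemma \ref{lem:mult}, the corresponding maps $\Theta_{\hat\Phi}$ differ by conjugation with the unitary $\dot E(v)$.

Restricting $\Theta_{\hat\Phi}$ to the coordinates in $\mathbb{N}$ gives an isomorphism $\Theta:M(A_1)^\infty\to M(A_2)^\infty$ that maps $A_1^\infty$ onto $A_2^\infty$. For $a\in A_1$, choose a representative $(\Theta_t(a))_t$ of $\Theta(a)$ with entries in $A_2$. By Theorem \ref{thm:lift} and Proposition \ref{pro:cauchy}, the Cauchy property \eqref{eq:cauchy} holds for each of our resolvable subsets of $M(A_1)$, with unitaries in $M(A_2)$. By approximation, it holds for every finite subset of $A_1$.

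We turn this into a homomorphism by a standard argument (compare \cite[Section 4]{Ga}). Let $F_1\subset F_2\subset\cdots$ be finite subsets of $A_1$ with dense union. Choose $t_1<t_2<\cdots$ such that the infimum in \eqref{eq:cauchy} for $F_n$ is less than $2^{-n}$ whenever $t,t'\geq t_n$. Put $u_t:=1$ for $t\leq t_1$. Inductively, for $t_n<t\leq t_{n+1}$, choose a unitary $u_t\in M(A_2)$ with
$$
\|u_t\Theta_t(a)u_t^*-u_{t_n}\Theta_{t_n}(a)u_{t_n}^*\|<2^{-n},\qquad a\in F_n.
$$
Then $u_t\Theta_t(a)u_t^*$ converges in $A_2$ for all $a\in\bigcup_nF_n$. So the unitary $u=(u_t)_t\in M(A_2)^\infty$ conjugates $\Theta(A_1)$ into the constants. We obtain a homomorphism
$$
\theta_\Phi:=\Ad(u)\circ\Theta|_{A_1}:A_1\to A_2.
$$
Unitaries of $M(A_2)^\infty$ lift to sequences of unitaries. Hence $\theta_\Phi$ does not depend on $\hat\Phi$ or $u$, up to $\approx$.

We verify the three properties for these homomorphisms. Let $\Theta'$ and $u'$ be the corresponding objects for $\Psi$. We may normalize $\Psi\circ\Phi$ by $\hat\Psi\circ\hat\Phi$, and its lift is $\Theta'\circ\Theta$ by Theorem \ref{thm:lift} (ii). For $a\in A_1$ we have
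$$
\Theta'(\Theta(a))=\Ad(\Theta'(u)^*u'^*)\bigl(\theta_\Psi(\theta_\Phi(a))\bigr),
$$
which proves (i). In the situation of (ii), our identifications turn $\alpha$ into a perturbation of $\id\otimes\alpha$ by a unitary multiplier. So we may take $\hat\Phi=Q(\id\otimes\alpha)$. Then $\Theta$ applies $\alpha$ in each coordinate, and (ii) follows.

For (iii), note that $\hat\Phi_0$ and $\Phi$ induce the same map in $K$-theory, since they differ by conjugation with isometries and unitaries. By Theorem \ref{thm:lift} (iii), the restriction of $\Theta$ to the constants is a morphism from the extension $0\to A_1\to M(A_1)\to Q(A_1)\to0$ to
$$
0\to A_2^\infty\to M(A_2)^\infty\to Q(A_2)^\infty\to0.
$$
On the quotients it is $\hat\Phi_0$, followed by the inclusion of the constants. On the ideals it is unitarily equivalent to $\theta_\Phi$, followed by the inclusion of the constants. Now (iii) follows from the naturality of the boundary maps and the injectivity of $K_*(A_2)\to K_*(A_2^\infty)$.

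Finally, (i) and (ii) give $\theta_{\Phi^{-1}}\circ\theta_\Phi\approx\id$ and $\theta_\Phi\circ\theta_{\Phi^{-1}}\approx\id$. By Theorem \ref{thm:elliott}, we may replace each $\theta_\Phi$ with an approximately unitarily equivalent isomorphism. This does not affect (i), (ii) or (iii).
\end{proof}

\begin{cor}\label{cor:main}
Let $A$ and $B$ be separable locally subhomogeneous C$^*$-algebras. Then $Q(A\otimes\mathbb{K})$ is isomorphic to $Q(B\otimes\mathbb{K})$ if and only if $A\otimes\mathbb{K}$ is isomorphic to $B\otimes\mathbb{K}$.
\end{cor}

Let $\overline{\mathrm{Inn}}(A)$ denote the group of approximately inner automorphisms of $A$. Taking $A=B$ in Theorem \ref{thm:main} gives the following corollary.

\begin{cor}\label{cor:aut}
Let $A$ be a stable separable locally subhomogeneous C$^*$-algebra. Then there is a surjective group homomorphism
$$
\mathrm{Aut}(Q(A))\to\mathrm{Aut}(A)/\overline{\mathrm{Inn}}(A)
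$$
that is trivial on inner automorphisms and sends $Q(\alpha)$ to the class of $\alpha$. An automorphism of $K_{*+1}(Q(A))\cong K_*(A)$ is induced by an automorphism of $Q(A)$ if and only if it is induced by an automorphism of $A$.
\end{cor}

For $A=\mathbb{K}$, the last assertion is the invariance of the Fredholm index proved in \cite{Ind}.

We also obtain a rigidity result for finite group actions. The Rohlin property and almost stable rank one are understood as in \cite{Na}.

\begin{cor}
Let $A$ and $B$ be stable separable locally subhomogeneous C$^*$-algebras, and assume that $B$ has almost stable rank one. Let $\alpha$ and $\beta$ be actions of a finite group $G$ on $A$ and $B$ with the Rohlin property. Then $\alpha$ and $\beta$ are conjugate if and only if there is an isomorphism $\Phi:Q(A)\to Q(B)$ such that $\Phi\circ Q(\alpha_g)\circ\Phi^{-1}\circ Q(\beta_g)^{-1}$ is inner for every $g\in G$.
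\end{cor}
\begin{proof}
A conjugacy induces such a $\Phi$. Conversely, given $\Phi$, Theorem \ref{thm:main} shows that $\theta_\Phi\circ\alpha_g\circ\theta_\Phi^{-1}\approx\beta_g$ for every $g\in G$. By \cite[Theorem 3.5]{Na}, two actions with the Rohlin property on a separable C$^*$-algebra with almost stable rank one are conjugate if they are approximately unitarily equivalent at each group element.
\end{proof}

Local subhomogeneity enters the proof of Theorem \ref{thm:main} only through Corollary \ref{cor:dense}. For arbitrary stable separable $A$ and $B$, Lemma \ref{lem:normal} and Theorem \ref{thm:lift} still show that $Q(A)\cong Q(B)$ implies $A^\infty\cong B^\infty$ and $M(A)^\infty\cong M(B)^\infty$. We do not know whether the Cauchy property \eqref{eq:cauchy} can always be arranged.

\begin{que}
Does Corollary \ref{cor:main} hold in ZFC for all separable C$^*$-algebras?
\end{que}

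\end{document}
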